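\documentclass[12pt, reqno, letterpaper]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{Vol}
\DeclareMathOperator{\diam}{diam}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\epsilon}
\newcommand{\lam}{\lambda}
\newcommand{\pa}{\partial}
\newcommand{\II}{\mathrm{I\!I}}

\begin{document}

\title[Excision and collapsing of spheres]{An excision theorem for the Bakry-\'Emery Ricci curvature and applications to collapsing of spheres}
\author{Claude}
\date{Autonomous unpublished manuscript}

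\begin{abstract}
We show that a thin tube around any submanifold of codimension at least three can be cut out of a weighted manifold so that a strict lower bound on the finite dimensional Bakry-\'Emery Ricci curvature survives, the boundary is convex, and distances hardly change.

Applications are given to collapsing under a lower bound on the ordinary Ricci curvature. For each $n\ge 6$ there are metrics on the standard sphere $S^n$, with uniformly positive Ricci curvature, whose limit is contractible and locally contractible but has no open subset which is a manifold. This answers in the negative two questions of Hupp, Naber and Wang, who asked whether bounded homology forces a manifold structure on an open dense set.

We also prove that every closed simply connected Riemannian manifold is a limit of spheres of a fixed dimension with Ricci curvature bounded below, and that Ricci limit spaces of arbitrarily large rectifiable dimension can have topological dimension two.
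\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

A central problem in the study of Ricci curvature is to describe the Gromov-Hausdorff limits $X$ of $n$ dimensional manifolds $M_j$ whose Ricci curvature has a common lower bound. By the work of Cheeger and Colding \cite{ChCo} and of Colding and Naber \cite{CN}, such a space is $k$-rectifiable, with respect to a limit measure, for a unique integer $k\le n$, called its rectifiable dimension. If $k=n$, an open dense subset of $X$ is a topological manifold \cite{ChCo}. In the collapsed case $k<n$ the picture is different. Pan and Wei \cite{PW} found limits whose Hausdorff dimension exceeds $k$. Hupp, Naber and Wang \cite{HNW} constructed limits with $k=4$ and $n=6$ in which no open set is a manifold, by taking connected sums with a dense family of copies of $\mathbb{CP}^2$. Zhou \cite{Zh} obtained the same conclusion for every $k\ge3$ by removing a dense family of balls.

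In these last examples the homology of $M_j$ grows without bound, and the homology of $X$ is infinitely generated. It is natural to suspect that this is the reason for the pathology, and the following two questions are raised in \cite[Questions 1.1 and 1.2]{HNW}.
\begin{itemize}
\item[(Q1)] If the number of generators of $H_*(M_j;\Z)$ is uniformly bounded, is $X$ a topological manifold on an open dense subset?
\item[(Q2)] Is a finite dimensional $RCD$ space with finitely generated homology a topological manifold on an open dense subset?
\end{itemize}
We know of no earlier answer to either of them. In this paper we show that both answers are negative, even if all $M_j$ are diffeomorphic to a standard sphere and $X$ is contractible and locally contractible.

Our approach has a point in common with the paper \cite{ZZ} of Q.~S. Zhang and M. Zhu. They observed that, along a geodesic, the extra term in $\Ric+\Hess f$ or $\Ric+\frac12\mathcal L_Vg$ is an ordinary derivative, so that it can be integrated in the Riccati equation. From this they deduced that a drift with a singularity of order $\alpha<1$ does no harm to the Cheeger-Colding theory of the underlying manifold. The same radial identity appears here, at the critical order $\alpha=1$. Since the potential enters the radial curvature only through its derivatives in one variable, it can be prescribed by an ordinary differential equation. In this way we make it pay for the negative curvature which is needed to turn the concave boundary of a thin tube into a convex one.

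The outcome is an excision theorem (Theorem \ref{thexc}), which applies to every submanifold of codimension at least three, including those that end on the boundary. No condition is imposed on the geometry of the submanifold. Thus a hole made at one step can be cancelled topologically at the next. Our main results are the following.

\begin{theorem}[Spheres with a nowhere manifold limit, Theorem \ref{thmain} below]\label{th1}
Let $k\ge4$ and $\lam<k-1$. There are smooth metrics $g_j$ on the standard sphere $S^{k+2}$ with $\Ric_{g_j}>\lam g_j$ which converge in the Gromov-Hausdorff sense to a compact space $X$ with the following properties.

(a). $X$ has rectifiable dimension $k$.

(b). $X$ is homeomorphic to a retract of a disc. In particular it is contractible and locally contractible.

(c). No nonempty open subset of $X$ is a topological manifold, with or without boundary.
\end{theorem}

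Being a Ricci limit, $X$ is an $RCD(\lam,k+2)$ space, so this one example settles both (Q1) and (Q2). For $k=4$ the dimensions are those of \cite{HNW}. The next result shows, more generally, how little the topology of a collapsing sequence says about its limit.

\begin{theorem}[Smooth limits of spheres, Theorem \ref{thsph} below]\label{th2}
A closed connected Riemannian manifold $Y^k$ is a Gromov-Hausdorff limit of metrics on a fixed sphere $S^n$, $n\ge2$, with Ricci curvature uniformly bounded below, if and only if it is simply connected. If $Y$ is $2$-connected and $\Ric_Y>\lam$, one can take $n=k+2$ and keep the lower bound $\lam$.
\end{theorem}

Under a lower bound on the sectional curvature, the sphere would have to fiber over $Y$, by Yamaguchi \cite{Ya}. Approximation theorems with no control of the curvature go back to Ferry and Okun \cite{FO}.

\begin{theorem}[Topological dimension two, Theorem \ref{thdim} below]\label{th3}
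For every $k\ge3$ there is a limit of closed $(k+2)$-manifolds with uniformly positive Ricci curvature which has rectifiable dimension $k$ and covering dimension $2$.
\end{theorem}

Several ingredients are borrowed. The passage from weighted manifolds to warped products with a small sphere is due to Lott \cite{Lo}, and the use of an $S^2$ factor to pay for local changes of topology is taken from \cite{HNW} and \cite{Zh}. The excision of points is in essence the construction of \cite{Zh}. The last stage of our model resembles the examples in \cite{PW}, and the general plan of working in a thin tube is that of Gromov and Lawson \cite{GL}. Reiser and Tripaldi \cite{RT} used a weight to compensate for a convex warping function. They proved a connected sum theorem for finite dimensional Bakry-\'Emery bounds, and a surgery theorem, along round totally geodesic spheres, for the infinite dimensional bound. See also Li \cite{Li}. Here it is essential both that the submanifold is arbitrary and that the synthetic dimension stays equal to $k+2$.

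The paper is organized as follows. Section 2 contains the curvature formulas and some preparations at the boundary. The excision theorem is proven in Section 3, first in a Euclidean model and then in general. In Section 4 we convert weighted manifolds with convex boundary into closed Riemannian manifolds and pass to limits. The three theorems are proven in Section 5. Two lemmas of a standard nature are proven in the appendices.

\section{The Bakry-\'Emery Ricci condition and convex boundaries}

\subsection{Curvature in the radial direction}

Throughout the paper $\lam\in\R$ is fixed, $W$ is a compact connected manifold of dimension $k\ge3$, and for a metric $g$ and a smooth function $f$ we write
\[
\Ric_f=\Ric+\Hess f-\tfrac12\,df\otimes df,\qquad \mu=e^{-f}dV_g .
\]
This is the Bakry-\'Emery Ricci tensor with two extra dimensions. The length distance of $(W,g)$ is denoted by $d_g$. Second fundamental forms of boundaries are taken with respect to the outward normal, so that a Euclidean ball has $\II>0$.

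Let $g=dt^2+h_t$, let a prime denote $\pa_t$, and put $A=\frac12h^{-1}h'$ and $\psi=\tr A-f'$. The $t$-lines are geodesics, so $\Hess f(\pa_t,\pa_t)=f''$. As in \cite{ZZ}, this term merges with the Riccati equation $\Ric(\pa_t,\pa_t)=-(\tr A)'-|A|^2$, and we get
\begin{equation}\label{ricc}
\Ric_f(\pa_t,\pa_t)=-\psi'-|A|^2-\tfrac12(f')^2 .
\end{equation}
No other component of $\Ric_f$ contains $f''$. Indeed, by the Gauss, Codazzi and Riccati equations,
\begin{equation}\label{second}
\Ric_f=-\tfrac12h''+\left(f''-\tfrac12\tr_hh''\right)dt^2+Q,
\end{equation}
where $Q$ is a smooth function of $(h,f)$ and of those derivatives of order at most two which involve $\pa_t$ at most once.

Suppose now that $h_t=b(t)^2|dx|^2+a(t)^2g_{S^d}$ on $\R^m\times S^d$ and that $f=f(t)$. Then $\Ric_f$ is diagonal, and its values on unit vectors tangent to $\R^m$ and to $S^d$ are, respectively,
\begin{equation}\label{warp}
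-\Big(\frac{b'}b\Big)'-\psi\frac{b'}b\qquad\text{and}\qquad \frac{d-1}{a^2}-\Big(\frac{a'}a\Big)'-\psi\frac{a'}a .
\end{equation}

\begin{definition}
We call $(W,g,f)$ \emph{admissible} if $\Ric_f>\lam g$ and $\pa W$ is either empty or smooth with $\II>0$.
\end{definition}

\begin{definition}
Let $W'\subset W$ be a compact connected domain, possibly with corners. We call $(W',g',f')$ an \emph{$\e$-modification} of $(W,g,f)$ if

(M1) $g'\ge(1-\e)g$ on $W'$;

(M2) $d_{g'}\le d_g+\e$ on $W'\times W'$, and $W'$ is $\e$-dense in $(W,d_g)$;

(M3) $\mu'-\mu$ has total variation at most $\e$, where $\mu'$ is extended by zero.
\end{definition}

For $\e,\e'\le\frac12$, an $\e'$-modification of an $\e$-modification is a $2(\e+\e')$-modification. We will use this without comment.

A compact submanifold $Z\subset W$ is called \emph{straight} if $\pa Z=Z\cap\pa W$ and, near $\pa W$, $Z$ is the union of the geodesics normal to $\pa W$ which start on $\pa Z$. By uniqueness of collars, a submanifold transverse to $\pa W$ is made straight by a $C^0$-small isotopy supported in an arbitrarily thin neighborhood of $\pa W$.

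\subsection{Gluing, corners and collars}

The first lemma is a form of Perelman's gluing theorem \cite{Pe}; the weighted version for $\lam=0$ is in \cite[Theorem A]{RT}. As we need an arbitrary $\lam$, a proof is given in Appendix I.

\begin{lemma}[Gluing]\label{lemglue}
Let $\Sigma$ be closed. Let $g_\pm=dt^2+h_\pm$ and $f_\pm$ be defined for small $\pm t\ge0$ on $\R\times\Sigma$, and suppose $\Ric_{f_\pm}>\lam g_\pm$. Assume that at $t=0$
\[
h_-=h_+,\qquad f_-=f_+,\qquad h_-'>h_+',\qquad f_-'\le f_+' .
\]
Then the glued pair can be changed in an arbitrarily thin neighborhood of $t=0$, by an arbitrarily $C^0$-small amount, into a smooth pair $(g=dt^2+h,\,f)$ with $\Ric_f>\lam g$. If $f_\pm\equiv0$, then $f\equiv0$.
\end{lemma}

\begin{lemma}[Corners]\label{lemcorner}
Let $(V,g,f)$ be compact and connected with $\Ric_f>\lam g$. Suppose that $\pa V$ is the union of two smooth faces, each with $\II\ge0$, which are orthogonal where they meet. Then for each $\e>0$ there is an admissible $\e$-modification, whose underlying manifold is obtained by rounding the corner of $V$ in an arbitrarily small neighborhood of it.
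\end{lemma}

\begin{proof}
See Appendix II.
\end{proof}

The next lemma will let us treat the boundary by reflection. Only the metric is made symmetric, not the potential.

\begin{lemma}[Even collar]\label{lemcollar}
Let $(W,g,f)$ be admissible, $\pa W\neq\emptyset$, and let $Z$ be straight. For each $\e>0$ there is an $\e$-modification $(W,g',f')$ with $\Ric_{f'}>\lam g'$, for which $Z$ is still straight, and such that $g'=dt^2+\cos^2(Ct)\,h$ near $\pa W=\{t=0\}$ for some constant $C$ and some metric $h$ on $\pa W$.
\end{lemma}

\begin{proof}
Let $h_0$ and $f_0$ be the restrictions of $g$ and $f$ to $\pa W$, and fix $K>\sup\pa_\nu f$. On $[-\delta,0]\times\pa W$ put
\[
g_+=dt^2+\frac{\cos^2(Ct)}{\cos^2(C\delta)}\,h_0,\qquad f_+=f_0+K(t+\delta).
\]
For fixed $C$, as $\delta\to0$, the tensor $\Ric_{f_+}$ tends uniformly to $C^2\big((k-1)dt^2+h_0\big)$ plus a tensor that does not depend on $C$. So $\Ric_{f_+}>\lam g_+$ if $C$ is large and then $\delta$ is small. At $t=-\delta$ we have $h_+'=2C\tan(C\delta)h_0$, which is less than $2\II_{\pa W}$ for small $\delta$. Hence Lemma \ref{lemglue} attaches this collar to $W$ along $t=-\delta$.

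Finally, identify the enlarged manifold with $W$ by a diffeomorphism which changes only the normal coordinate and tends to the identity in $C^1$ as $\delta\to0$. The resulting pair tends to $(g,f)$ in $C^0$, which gives (M1)--(M3). The normal geodesics are unchanged as sets.
\end{proof}

\section{Excision in codimension three}

In this section $c\ge3$ is the codimension, and we set
\[
m=k-c,\qquad d=c-1\ge2,\qquad \beta=\frac1{4k^2},\qquad \gamma=\frac{\beta}{1+\beta}.
\]

\subsection{The Euclidean model}

Let $g_E$ be the flat metric on $\R^m\times\R^c$, and let $\rho$ be the distance to $\R^m\times\{0\}$.

\begin{proposition}[Model]\label{propmodel}
There are $\rho_*\in(0,1)$ and smooth functions $B>0$, $D$, $F$ of $\rho\in[\rho_*,\infty)$ such that

(a). $B=\rho^{-\gamma}$, $D=0$ and $F=-(k-2)\gamma\log\rho$ for $\rho\ge1$;

(b). $\hat g=B^2g_E+D\,d\rho^2$ is a metric on $\{\rho\ge\rho_*\}$, and $\Ric_F>0$ for $\hat g$;

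(c). the boundary $\{\rho=\rho_*\}$ has $\II>0$.
\end{proposition}

\begin{proof}
We use a variable $\sigma\in(-\infty,T]$ which increases towards the boundary. In this proof a prime denotes $d/d\sigma$. Put
\[
\hat g=s^2d\sigma^2+b^2|dx|^2+a^2g_{S^d},\qquad s=(1+\beta)e^{-\sigma},\qquad b=e^{\beta\sigma},
\]
and determine $a$ and $F$ from two functions $y(\sigma)$, $z(\sigma)$ by
\[
a'=-ya,\qquad F'=z,\qquad a(0)=1,\quad F(0)=0 .
\]
We will have $y=1$ and $z=z_0:=(k-2)\beta$ for $\sigma\le0$, and $y\ge-\beta/2$ everywhere. Then $\rho:=a/b$ is strictly decreasing, since $(\log\rho)'=-(y+\beta)$. In terms of $\rho$ the metric has the form stated in (b), with $B=b$ and $D=(s\,d\sigma/d\rho)^2-b^2$. For $\sigma\le0$ we have $\rho=e^{-(1+\beta)\sigma}$, which gives (a).

The arclength satisfies $dt=s\,d\sigma$, and $\psi=-P/s$ with
\[
P=d\,y-m\beta+z .
\]
By \eqref{ricc} and \eqref{warp}, the values of $s^2\Ric_F$ on unit vectors in the three principal directions are
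\begin{equation}\label{three}
\begin{aligned}
R_1&=P'+d\,y(1-y)+z\left(1-\frac z2\right)-m\beta(1+\beta),\\
R_2&=\beta(P-1),\\
R_3&=(d-1)\frac{s^2}{a^2}+y'-y(P-1).
\end{aligned}
\end{equation}
Note also that $(\log(s/a))'=y-1$.

For $\sigma\le0$ we have $s/a=1+\beta$ and $P-1=(d-1)(1+\beta)$. Therefore
\begin{equation}\label{start}
R_1=(d-1)\beta-\left(\frac{(k-2)^2}2+m\right)\beta^2>0,\qquad R_2=R_3=(d-1)\beta(1+\beta)>0 .
\end{equation}

{\it Step 1: a path in the $(y,z)$ plane.} Consider the broken line
\[
(1,z_0)\longrightarrow\left(1,\tfrac32\right)\longrightarrow\left(-\tfrac\beta2,\tfrac32\right).
\]
We claim that $R_1-P'$ and $R_2$, which depend only on $(y,z)$, are positive on it. On the second segment, $d\,y(1-y)\ge-d\beta$, so that
\[
R_1-P'\ge\tfrac38-2k\beta>0,\qquad P-1\ge\tfrac12-k\beta>0 .
\]
On the first segment both quantities are concave in $z$, and they are positive at the two endpoints. This proves the claim.

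Parametrize the broken line smoothly on an interval of length $T_1$, with $(y,z)$ constant near the two ends and near the corner, and so slowly that $R_1>0$. While it is being traversed, $R_3\ge s^2/a^2-C_1$ for a constant $C_1$ depending only on this parametrization, and $s/a$ stays above $e^{-2T_1}$ times its initial value. So $R_3>0$ as well, provided $s/a$ is large enough when the path begins.

{\it Step 2: making the sphere small first.} Starting at $\sigma=0$, keep $z=z_0$. Raise $y$ from $1$ to $1+\eta$, hold it there on an interval of length $T_0$, and lower it back to $1$, always with $|y'|\le\eta$. The ratio $s/a$ does not decrease. Hence each $R_i$ is at least its value in \eqref{start} minus $C(k)\eta$. Fix $\eta$ so small that all three stay positive. At the end, $s/a\ge e^{\eta T_0}$. We choose $T_0$ so large that the requirement of Step 1 is met, and then follow the path of Step 1.

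This proves (b). At the final value $\sigma=T$ we have $y=-\beta/2$, so $a'>0$ and $b'>0$. This is (c).
\end{proof}

\subsection{The general case}

We now come to the main result of the section.

\begin{theorem}[Excision]\label{thexc}
Let $(W,g,f)$ be admissible and let $Z\subset W$ be a straight submanifold of codimension $c\ge3$. For every $\e>0$ and every neighborhood $U$ of $Z$ there is an admissible $\e$-modification $(W',g',f')$, such that $W'$ is obtained from $W$ by deleting an open tubular neighborhood of $Z$ and rounding the corner, and $W\setminus W'\subset U$.
\end{theorem}

\begin{proof}
If $\pa W\neq\emptyset$, we first apply Lemma \ref{lemcollar}. After that, $g$ extends smoothly to the double of $W$, and the double of $Z$ is a smooth closed submanifold. Both are invariant under the reflection. Extend $f$ smoothly in any way; the curvature inequality is used and claimed only on $W$. Let $\rho$ be the distance to $Z$. There is a constant $C$ such that, near $Z$,
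\begin{equation}\label{lap}
\Delta\rho\ge\frac{c-1}\rho-C .
\end{equation}
We will change $(g,f)$ only on $\{\rho\le\rho_1\}$, where $\rho_1$ is small.

{\it Step 1: a conformal change.} Put $\tilde g=e^{2u}g$ and $\tilde f=f+(k-2)u$. With this choice of $\tilde f$ the Hessian of $u$ cancels (compare \cite{St}), and the standard formulas give
\[
\widetilde\Ric+\widetilde\Hess\tilde f=\Ric+\Hess f-(k-2)du\otimes du-du\otimes df-df\otimes du-\big(\Delta u-\langle\nabla f,\nabla u\rangle\big)g .
\]
Subtracting $\frac12d\tilde f\otimes d\tilde f$, we obtain
\begin{equation}\label{conf}
\widetilde\Ric_{\tilde f}\ge\Ric_f-\Big(\Delta u+\frac{k(k-2)}2|\nabla u|^2+(k+1)|\nabla f||\nabla u|\Big)g .
\end{equation}
Let $\tau=\log(\rho_1/\rho)$. Take $u$ to be a function of $\tau$ which vanishes for $\tau\le0$, and whose derivative $\theta=du/d\tau$ is nondecreasing with values in $[0,\gamma]$. Write $\dot\theta=d\theta/d\tau$. Then $|\nabla u|=\theta/\rho$, and by \eqref{lap},
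\[
\Delta u\le\rho^{-2}\big(\dot\theta-(c-2)\theta+C\rho\theta\big).
\]
Since $c\ge3$ and $\gamma\le1/(4k^2)$, inequality \eqref{conf} yields, for small $\rho_1$,
\begin{equation}\label{gain}
\widetilde\Ric_{\tilde f}\ge\Ric_f+\rho^{-2}\Big(\frac\theta2-\dot\theta\Big)g .
\end{equation}

Choose $\theta$ with $\theta(1)>0$, and so small in $C^1[0,1]$ that $\widetilde\Ric_{\tilde f}>\lam\tilde g$ holds for $0\le\tau\le1$. For $\tau\ge1$ let $\theta$ grow with $\dot\theta\le\theta/4$ until it reaches $\gamma$, and let it be constant afterwards. In this range the last term of \eqref{gain} is at least $\frac14\theta\rho^{-2}g$. On the other hand $u\le\theta\tau$, so that
\[
e^{2u}-1\le2\theta\tau e^{2\gamma\tau}\le2\theta e^{2\tau}=2\theta\rho_1^2\rho^{-2}.
\]
Thus, if $8|\lam|\rho_1^2\le1$, then $\widetilde\Ric_{\tilde f}>\lam\tilde g$ on all of $W\setminus Z$. We record that
\begin{equation}\label{ubound}
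1\le e^u\le(\rho_1/\rho)^\gamma\quad\text{for }\rho\le\rho_1,
\end{equation}
and that $e^u=\Lambda\rho^{-\gamma}$ for $\rho\le\rho_2$, with some constants $\Lambda,\rho_2>0$.

{\it Step 2: inserting the model.} Let $\rho_0<\rho_2/2$. On the region $\Omega=\{\rho_*\rho_0\le\rho\le2\rho_0\}$ we redefine
\[
\begin{aligned}
\tilde g&=\Lambda^2\rho_0^{-2\gamma}\big(B(\rho/\rho_0)^2g+D(\rho/\rho_0)\,d\rho^2\big),\\
\tilde f&=f+F(\rho/\rho_0)+(k-2)\log(\Lambda\rho_0^{-\gamma}).
\end{aligned}
\]
By Proposition \ref{propmodel}(a), this agrees with Step 1 where $\rho\ge\rho_0$. So we have a smooth pair on $V=W\cap\{\rho\ge\rho_*\rho_0\}$.

Let $\rho_0\to0$ with everything else fixed. In Fermi coordinates at a point $p\in Z$, dilated by $\rho_0^{-1}$, the function $\rho/\rho_0$ is the Euclidean distance to $\R^m$. Moreover $\rho_0^{-2}g\to g_E$ and $f-f(p)\to0$ smoothly on compact sets, uniformly in $p$. Put $L=\Lambda\rho_0^{1-\gamma}$, so that $L\to0$. Then on $\Omega$ the pair $(L^{-2}\tilde g,\tilde f)$ converges smoothly, up to adding constants to $\tilde f$, to the model $(\hat g,F)$ on $\{\rho_*\le\rho\le2\}$. Hence for small $\rho_0$ and some $\kappa>0$ independent of $\rho_0$,
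\[
\widetilde\Ric_{\tilde f}\ge\kappa L^{-2}\tilde g>\lam\tilde g\quad\text{on }\Omega,
\]
and the face $\{\rho=\rho_*\rho_0\}$ is strictly convex. The metric $\tilde g$ is invariant under the reflection. So the other face $V\cap\pa W$ is totally geodesic, and the two faces are orthogonal.

{\it Step 3: distances and measures.} We check that $(V,\tilde g,\tilde f)$ is an arbitrarily small modification. Outside $\Omega$ we have $\tilde g\ge g$ by \eqref{ubound}. On $\Omega$ the same is true for small $\rho_0$, because $\Lambda\rho_0^{-\gamma}\to\infty$. This gives (M1).

In the region of Step 1, $\tilde\mu=e^{2u}\mu$, while $\tilde\mu(\Omega)=O(\Lambda^2\rho_0^{c-2\gamma})$. By \eqref{ubound}, both $\mu$ and $\tilde\mu$ give mass $O(\rho_1^c)$ to $\{\rho\le\rho_1\}$ once $\rho_0$ is small. This gives (M3).

For (M2), fix a small $\eta>0$ before choosing $\rho_1$. Take a finite subset of $W_\eta=W\cap\{\rho\ge\eta\}$ which is $\eta$-dense for the length distance of $W_\eta$. By general position, any two of its points $p,q$ are joined by a path in $W\setminus Z$ of length at most $d_g(p,q)+\eta$. Choose $\rho_1<\eta$ so small that these finitely many paths avoid $\{\rho\le\rho_1\}$. The $\tilde g$-length of a radial segment from $\rho=\rho_*\rho_0$ to $\rho=\rho_1$ is at most
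\[
\int_0^{\rho_1}(\rho_1/\rho)^\gamma d\rho+O(L)\le2\rho_1 .
\]
Therefore every point of $V$ is joined to the finite set by a path of $\tilde g$-length at most $4\eta$ and $g$-length at most $2\eta$. It follows that $d_{\tilde g}\le d_g+13\eta$ on $V$. Clearly $V$ is $\eta$-dense in $W$.

An application of Lemma \ref{lemcorner} finishes the proof.
\end{proof}

\begin{remark}
The potential just constructed has gradient comparable to $1/\rho$, measured with $g$, over a long range of scales. This is the borderline order which the hypotheses of \cite{ZZ} exclude. The assumption $c\ge3$ enters through the factor $c-2=d-1$ in \eqref{gain} and \eqref{three}.
\end{remark}

\section{Warped products and limit spaces}

In this section, measures are normalized to have mass one whenever we speak of measured Gromov-Hausdorff convergence. We first remove the weight and the boundary, at the cost of two dimensions.

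\begin{proposition}\label{proplift}
Let $(W,g,f)$ be admissible with $\Sigma=\pa W\neq\emptyset$. Then the closed manifold
\[
N=\pa(W\times D^3)=(W\times S^2)\cup(\Sigma\times D^3)
\]
carries smooth metrics with $\Ric>\lam$ which converge to $(W,d_g,\mu)$ in the measured Gromov-Hausdorff sense.
\end{proposition}

\begin{proof}
Let $w=e^{-f/2}$. On $W\times S^2$ take the metric $g+\e^2w^2g_{S^2}$, as in \cite{Lo}. Its Ricci tensor is block diagonal. It equals $\Ric-2w^{-1}\Hess w=\Ric_f$ on $TW$, and its value on unit vectors tangent to $S^2$ is $\e^{-2}w^{-2}+O(1)$. So $\Ric>\lam$ for small $\e$. The second fundamental form of the boundary is block diagonal, equal to $\II_\Sigma$ on $T\Sigma$, and bounded on unit vectors tangent to $S^2$.

Let $(D^3,g_D)$ be the smaller cap which a unit $2$-sphere bounds in the round $3$-sphere of radius $2$. Let $\phi\ge0$ solve $\Delta\phi=-1$ on $D^3$, with $\phi=0$ on $S^2$. With $h=g|_\Sigma$, give $\Sigma\times D^3$ the metric
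\[
b^2h+a^2g_D,\qquad a=\e w|_\Sigma,\qquad b=1+C\e^2\phi .
\]
It is conformal to the product $a^{-2}h+b^{-2}g_D$. From this one finds the three blocks of its Ricci tensor, with all derivatives taken in $h$ or $g_D$:
\[
\begin{aligned}
\text{on }T\Sigma:&\quad \Ric_h-3a^{-1}\Hess a-a^{-2}\big(b\Delta b+(k-2)|\nabla b|^2\big)h,\\
\text{on }TD^3:&\quad \Ric_{g_D}-(k-1)b^{-1}\Hess b-b^{-2}\big(a\Delta a+2|\nabla a|^2\big)g_D,\\
\text{mixed}:&\quad k\;d\log a\otimes d\log b .
\end{aligned}
\]
Fix $C$ and let $\e\to0$. The first block tends to $\Ric_h-3w^{-1}\Hess w+Cw^{-2}h$. On unit vectors, the second block is at least a positive multiple of $\e^{-2}$, and the mixed one is $O(\e)$. Thus $\Ric>\lam$ if $C$ is large and then $\e$ is small.

The boundary of this piece is isometric to that of the first piece. Its second fundamental form is block diagonal. On unit vectors it is $O(\e)$ along $\Sigma$, and at least a positive multiple of $\e^{-1}$ along $S^2$. Since $\II_\Sigma>0$, the sum of the two second fundamental forms is positive definite for small $\e$. Lemma \ref{lemglue}, with zero potentials, now gives a smooth metric on $N$ with $\Ric>\lam$.

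Before the smoothing, the projection $N\to W$ does not increase lengths, paths in $W$ lift with the same length, and the fibers have diameter $O(\e)$. The volume measure of the first piece projects to $4\pi\e^2\mu$, and the second piece has volume $O(\e^3)$. As the smoothing is arbitrarily $C^0$-small, the convergence follows.
\end{proof}

Next we pass to the limit in an infinite sequence of modifications. We use two known facts. A Ricci limit space of rectifiable dimension $k'$ is covered, up to a null set of the limit measure, by countably many Lipschitz images of subsets of $\R^{k'}$ \cite{ChCo,CN}. The rectifiable dimension is lower semicontinuous under measured Gromov-Hausdorff convergence of $RCD(\lam,n)$ spaces \cite{Ki}.

\begin{proposition}\label{proplimit}
Let $(Y^k,h)$ be closed and connected with $\Ric>\lam h$, and let $(W_0,g_0,f_0)=(Y,h,0)$. For $j\ge0$ let $(W_{j+1},g_{j+1},f_{j+1})$ be an admissible $\e_j$-modification of $(W_j,g_j,f_j)$ with nonempty boundary. Suppose that $\sigma=\sum\e_j<\frac12\min(1,\vol Y)$, and put $X=\bigcap W_j\subset Y$. Then there is a distance $d$ on $X$ such that

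(a). $d$ induces the subspace topology, and $d_{GH}(X,Y)\le(\diam Y+3)\sigma$;

(b). $(X,d)$ is a Gromov-Hausdorff limit of the manifolds $\pa(W_j\times D^3)$, with suitable metrics satisfying $\Ric>\lam$;

(c). $X$ has rectifiable dimension $k$.
\end{proposition}

\begin{proof}
Write $d_j=d_{g_j}$ and $\sigma_j=\sum_{i\ge j}\e_i$. On $W_{j+1}$, conditions (M1) and (M2) give
\[
(1-\e_j)d_j\le d_{j+1}\le d_j+\e_j .
\]
Hence $\diam W_j\le D:=\diam Y+1$ and $|d_{j+1}-d_j|\le D\e_j$. Also $d_j\le2d_i$ on $W_i$ whenever $i\ge j$. So $d_j$ converges uniformly on $X\times X$ to a continuous function $d\ge\frac12d_0$, with $|d-d_j|\le D\sigma_j$. Thus $d$ is a distance which induces the subspace topology.

Given $x_j\in W_j$, choose successively $x_{i+1}\in W_{i+1}$ with $d_i(x_i,x_{i+1})\le\e_i$. These points converge to a point of $X$ within $d_j$-distance $2\sigma_j$ of $x_j$. Therefore $d_{GH}(X,W_j)\le(D+2)\sigma_j$, and (a) follows.

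By (M3), the measures $\mu_j$ converge in total variation to a measure $\mu$. It is nonzero, is carried by $X$, and is absolutely continuous with respect to $dV_h$. So $(W_j,d_j,\mu_j)\to(X,d,\mu)$ in the measured sense. Proposition \ref{proplift} and a diagonal argument give (b), with limit measure $\mu/\mu(X)$.

Let $k'$ be the rectifiable dimension of $X$. The inclusion $(X,d)\to(Y,h)$ is Lipschitz and $\mu\ll dV_h$, so the first fact above gives $k'\ge k$. Each $W_j$ is an $RCD(\lam,k+2)$ space by Proposition \ref{proplift}, so the second gives $k'\le k$.
\end{proof}

\section{Main theorems: manifold structure, limits of spheres, topological dimension}

We begin with the answer to (Q1) and (Q2). To rule out manifold charts of dimension less than $k$, we will keep many copies of a fixed polyhedron inside the limit. The following lemma is a standard instance of the van Kampen-Flores method; see \cite[Chapter 5]{Ma}.

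\begin{lemma}\label{lemP}
For $k\ge4$, let $\Pi$ be the join of the graph $K_{3,3}$ with a simplex of dimension $k-4$. Then $\Pi$ has dimension $k-2$ and embeds linearly in $\R^k$, but it has no topological embedding in $\R^{k-1}$.
\end{lemma}

\begin{proof}
Place $K_{3,3}$ linearly in $\R^3$, and use $e_4,\dots,e_k$ as the vertices of the simplex. This embeds $\Pi$ in $\R^k$.

The complex $\Pi$ is the join of two $3$-point sets and $k-3$ single points. So its deleted join is $S^1*S^1*S^0*\dots*S^0=S^k$, with the antipodal involution. If $\varphi:\Pi\to\R^{k-1}$ were continuous and injective, then
\[
tx\oplus(1-t)y\mapsto\big(2t-1,\ t\varphi(x)-(1-t)\varphi(y)\big)
\]
would be an odd map $S^k\to\R^k$ without zeros. This contradicts the Borsuk-Ulam theorem.
\end{proof}

\begin{theorem}[Spheres with a nowhere manifold limit]\label{thmain}
Let $k\ge4$, $\lam<k-1$ and $\e>0$. There are metrics on the standard $S^{k+2}$ with $\Ric>\lam$ converging to a space $X$ which has properties (a), (b), (c) of Theorem \ref{th1}, and whose Gromov-Hausdorff distance from the unit sphere $S^k$ is less than $\e$.
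\end{theorem}

\begin{proof}
Let $Y$ be the unit sphere $S^k$. In this proof all distances and diameters refer to the round metric. Fix numbers $\e_j>0$ with a sufficiently small sum, and let $\delta_j=2^{3-j}$.

{\it Step 1: the construction.} We construct a sequence $W_j$ as in Proposition \ref{proplimit}, together with sets $\Pi_1\subset\Pi_2\subset\cdots$. Each $\Pi_j$ is a finite union of copies of $\Pi$, every copy being linear in some smooth chart. For $j\ge1$ the following will hold.
\begin{itemize}
\item[(i)] $W_j$ is diffeomorphic to $D^k$, and $\Pi_j$ lies in its interior.
\item[(ii)] Every point of $W_j$ is at distance less than $\delta_j$ from $\pa W_j$.
\item[(iii)] For every $x\in W_j$, the ball $B(x,\delta_j)$ contains one of the copies of $\Pi$ in $\Pi_j$.
\item[(iv)] There is a retraction $r_j:W_j\to W_{j+1}$ which moves points by at most $3\delta_j$.
\end{itemize}
Obtain $W_1$ by applying Theorem \ref{thexc} to a point of $Y$, and let $\Pi_1$ be one copy of $\Pi$ in its interior. Since $\delta_1>\pi$, conditions (i)--(iii) hold.

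Suppose that $W_j$ and $\Pi_j$ are given. Choose interior points $x_1,\dots,x_l$ of $W_j$, outside $\Pi_j$, which are $\frac12\delta_{j+1}$-dense in $W_j$. By (ii), a shortest geodesic from $x_i$ to $\pa W_j$ lies in $W_j$ and has length less than $\delta_j$. Since $k\ge4$ and $\Pi_j$ has codimension two, we can perturb these geodesics into disjoint embedded arcs of diameter less than $2\delta_j$ which miss $\Pi_j$.

Apply Theorem \ref{thexc} to the set $\{x_1,\dots,x_l\}$, making the holes so small that each misses $\Pi_j$ and the other arcs. Cut the $i$-th arc at its last exit from the $i$-th hole, and adjust it near both ends so that it is straight for the new metric. The arcs have codimension $k-1\ge3$, so we may apply Theorem \ref{thexc} again, this time to their union, in a thin neighborhood which stays away from $\Pi_j$. Call the result $W_{j+1}$. With both modifications small enough, it is an admissible $\e_j$-modification of $W_j$.

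Now $W_j$ is recovered from $W_{j+1}$ by attaching, for each $i$, a $(k-1)$-handle (the tube) and then a $k$-handle (the hole). The attaching sphere of the $k$-handle contains exactly one of the two points of the belt sphere of the $(k-1)$-handle. So the handles cancel, and $W_{j+1}$ is diffeomorphic to $W_j$.

The closure $E_i$ of the $i$-th removed piece has diameter at most $3\delta_j$. It meets $W_{j+1}$ in a sphere with one disc removed and a cylinder $S^{k-2}\times[0,1]$ attached, that is, in a $(k-1)$-disc. By the Tietze extension theorem, $E_i$ retracts onto this disc. These retractions, with the identity on $W_{j+1}$, give (iv).

Every point of $W_{j+1}$ is within $\frac12\delta_{j+1}$ of some $x_i$, and $x_i\notin W_{j+1}$. This gives (ii) for $j+1$. Finally, add to $\Pi_j$ finitely many small copies of $\Pi$ in the interior of $W_{j+1}$, so that (iii) holds.

{\it Step 2: the limit.} Let $X=\bigcap W_j$. By (i), each $\pa(W_j\times D^3)$ is the standard $S^{k+2}$. Proposition \ref{proplimit} therefore gives the convergence, the closeness to $Y$, and property (a). It also allows us to work with the subspace topology of $X\subset Y$.

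By (iv), the maps $r_j\circ\dots\circ r_1$ converge uniformly on $W_1$. The limit is a continuous map $W_1\to X$ which is the identity on $X$. This proves (b).

If (c) failed, some nonempty open set $O\subset X$ would be homeomorphic to $\R^i$ for some $i$. All the $\Pi_j$ lie in $X$, so by (iii) the set $O$ contains a copy of $\Pi$. Lemma \ref{lemP} gives $i\ge k$. Since $O\subset Y$, invariance of domain shows that $i=k$ and that $O$ is open in $Y$. But by (ii), $X$ has empty interior in $Y$. This contradiction proves (c).
\end{proof}

\begin{remark}
For $k=3$ an arc has codimension two, and the proof does not apply. We leave (Q1) and (Q2) open in rectifiable dimension at most three.
\end{remark}

Next we determine which smooth manifolds are limits of spheres.

\begin{theorem}[Smooth limits of spheres]\label{thsph}
Let $(Y^k,h)$ be a closed connected Riemannian manifold with $\Ric>\lam h$.

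(a). If $Y$ is $2$-connected, it is a Gromov-Hausdorff limit of metrics on the standard $S^{k+2}$ with $\Ric>\lam$.

(b). If $Y$ is simply connected and $\lam<0$, the same holds with $S^n$ in place of $S^{k+2}$, for some $n$ which depends only on the manifold $Y$.

(c). If $Y$ is not simply connected, it is not a limit of metrics on $S^n$ for any $n\ge2$.
\end{theorem}

\begin{proof}[Proof of (a)]
By Proposition \ref{proplift}, it suffices to find, for every $\e>0$, an admissible $\e$-modification $W$ of $(Y,h,0)$ such that $\pa(W\times D^3)$ is diffeomorphic to $S^{k+2}$.

{\it Case 1:} $k\ge6$. By Smale \cite{Sm}, a closed $2$-connected manifold of dimension at least $6$ has a handle decomposition with one $0$-handle and no handles of index $1$ or $2$. The cocore of a handle of index $c$ has codimension $c$. Deleting a tubular neighborhood of the cocore of the last handle gives a manifold diffeomorphic to the union of the preceding handles. So we may remove the handles of index at least $3$ one at a time, in reverse order, each time making the cocore straight and applying Theorem \ref{thexc}. After finitely many arbitrarily small modifications we reach $W\cong D^k$.

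{\it Case 2:} $3\le k\le5$. By Poincar\'e duality $Y$ is a homotopy sphere. Excise one point. Then $W\times D^3$ is contractible, has simply connected boundary, and has dimension at least $6$. It is a disc by the $h$-cobordism theorem \cite{Sm}.
\end{proof}

\begin{proof}[Proof of (b)]
We have $\pi_2(Y)=H_2(Y;\Z)$. Choose circle bundles over $Y$ whose Euler classes form a basis of $\operatorname{Hom}(H_2(Y),\Z)$. By a theorem of Serre \cite[Th\'eor\`eme 1.6]{Gr}, every torsion class of $H^3(Y;\Z)$ is the Dixmier-Douady class of a principal $PU(N)$-bundle, for some $N$. Under the identification
\[
\operatorname{Tors}H^3(Y;\Z)=\operatorname{Hom}(\operatorname{Tors}H_2(Y),\mathbb Q/\Z),
\]
this class is, up to sign, the restriction of the boundary map $\pi_2(Y)\to\pi_1(PU(N))=\Z/N$. Choose such a bundle for each torsion class.

The fiber product $E$ of all these bundles is a principal bundle with a compact connected group $G$. The boundary map $\pi_2(Y)\to\pi_1(G)$ is injective and has finite cokernel. Since $\pi_2(G)=0$, the universal cover $\tilde E$ is closed and $2$-connected.

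Fix a connection and a bi-invariant metric on $G$, and scale the lengths in the fibers by $t$. By O'Neill's formulas \cite[9.70]{Be}, on unit vectors, the Ricci tensor of $E$ is $\Ric_h+O(t^2)$ horizontally, is nonnegative vertically, and has mixed terms $O(t)$. Since $\lam<0$, we get $\Ric>\lam$ for small $t$. The fibers of $\tilde E\to Y$ are connected and have diameter $O(t)$, so the lifted metrics on $\tilde E$ converge to $Y$. Apply (a) to each of them and take a diagonal sequence. This proves (b) with $n=\dim\tilde E+2$.
\end{proof}

\begin{proof}[Proof of (c)]
This part is well known. If compact length spaces converge to a closed manifold $Y$, their fundamental groups eventually surject onto $\pi_1(Y)$; see \cite{SW}.
\end{proof}

Every closed manifold satisfies $\Ric>\lam$ for some $\lam<0$, so Theorem \ref{th2} follows. Finally, we excise as much as the codimension restriction allows. Theorem \ref{th3} is the case $Y=S^k$ of the next result.

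\begin{theorem}[Topological dimension two]\label{thdim}
Let $(Y^k,h)$ be closed and connected, with $k\ge3$ and $\Ric>\lam h$, and let $\e>0$. There is a limit $X$ of closed $(k+2)$-manifolds with $\Ric>\lam$, such that $d_{GH}(X,Y)<\e$, the rectifiable dimension of $X$ is $k$, and its covering dimension is $2$.
\end{theorem}

\begin{proof}
Fix a smooth $2$-disc $\Delta\subset Y$. We construct a sequence as in Proposition \ref{proplimit}, with $\Delta$ in the interior of every $W_j$. Distances are measured with $h$.

Given $W_j$, take a smooth triangulation of $Y$ with mesh less than $2^{-j}$. Let $S$ be the subcomplex of its barycentric subdivision spanned by the barycenters of the simplices of dimension at least $3$. Then $\dim S=k-3$. There is a retraction $r$ of $Y\setminus S$ onto the $2$-skeleton of the triangulation which keeps every point in its own closed simplex.

We remove a slightly displaced copy of $S$, one skeleton $S^{(i)}$ at a time. Suppose that $W$ is the current admissible domain, and that $\Phi$ is a diffeomorphism of $Y$, moving points by less than $2^{-j}$, such that
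\[
\Phi(S)\cap\Delta=\emptyset,\qquad\Phi(S^{(i-1)})\cap W=\emptyset .
\]
For $i=0$ and $W=W_j$ such a $\Phi$ exists by general position. These conditions are $C^0$-open in $\Phi$. So after changing $\Phi$ slightly, we may assume that the images of the open $i$-simplices are transverse to $\pa W$, and then that $Z=\Phi(S^{(i)})\cap W$ is straight. It is a compact submanifold of codimension $k-i\ge3$. Excise it by Theorem \ref{thexc}, away from $\Delta$. After the step $i=k-3$ we have an admissible $\e_j$-modification $W_{j+1}$ of $W_j$ which misses $\Phi(S)$.

The map $r\circ\Phi^{-1}$ sends $X=\bigcap W_j$ to a $2$-dimensional polyhedron, and its fibers have diameter at most $4\cdot2^{-j}$. Since $j$ is arbitrary, Alexandroff's criterion gives $\dim X\le2$. Equality holds because $\Delta\subset X$. The other assertions follow from Proposition \ref{proplimit}.
\end{proof}

\begin{remark}
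The value $2$ is the smallest possible. In a compact Ricci limit of covering dimension one, every embedded circle is a retract, hence is not contractible. Ricci limits are semi-locally simply connected \cite{Wa}, so there are no small embedded circles, and small geodesic triangles are tripods. Since geodesics do not branch \cite{De}, small balls are intervals, and the rectifiable dimension is one.
\end{remark}

\section{Appendix I}

This appendix contains the proof of Lemma \ref{lemglue}. Fix a smooth function $\phi$ with $\phi(t)=\max(t,0)$ for $|t|\ge1$ and $\phi''>0$ on $(-1,1)$.

\begin{proof}[Proof of Lemma \ref{lemglue}]
Extend the pairs $p_\pm=(h_\pm,f_\pm)$ smoothly across $t=0$, and write $p_+-p_-=tq$ with $q=(q_h,q_f)$ smooth. At $t=0$ we have $q_h<0$ and $q_f\ge0$. Define
\[
p_\delta=p_-+\delta\,\phi(t/\delta)\,q .
\]
This equals $p_\pm$ for $\pm t\ge\delta$. Put $\chi=\phi'(t/\delta)\in[0,1]$. For $|t|\le\delta$,
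\[
\begin{aligned}
p_\delta&=p_\pm+O(\delta),\\
p_\delta'&=(1-\chi)p_-'+\chi p_+'+O(\delta),\\
p_\delta''&=(1-\chi)p_-''+\chi p_+''+\delta^{-1}\phi''(t/\delta)\,q+O(\delta),
\end{aligned}
\]
and the same holds for the derivatives along $\Sigma$. Let $\mathcal E(p)=\Ric_f-\lam g$. Since $Q$ in \eqref{second} is smooth, we obtain
\[
\mathcal E(p_\delta)=(1-\chi)\mathcal E(p_-)+\chi\,\mathcal E(p_+)+\delta^{-1}\phi''(t/\delta)\,\mathcal B+O\big(\chi(1-\chi)\big)+O(\delta),
\]
where
\[
\mathcal B=-\tfrac12q_h+\left(q_f-\tfrac12\tr_{h_\delta}q_h\right)dt^2 .
\]
For small $\delta$, the tensors $\mathcal E(p_\pm)$ and $\mathcal B$ are uniformly positive definite. So there is $\eta>0$ such that $\mathcal E(p_\delta)>0$ wherever $\chi(1-\chi)\le\eta$, for all small $\delta$. On the remaining set, $\phi''(t/\delta)$ has a positive lower bound independent of $\delta$, and the term containing $\delta^{-1}$ dominates the errors. Hence $\mathcal E(p_\delta)>0$ everywhere when $\delta$ is small. The other assertions are clear from the definition of $p_\delta$.
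\end{proof}

\section{Appendix II}

\begin{proof}[Proof of Lemma \ref{lemcorner}]
Choose a smooth function $v$ on $V$ whose outward normal derivative is positive along both faces. For small $\eta>0$, replacing $g$ by $e^{2\eta v}g$ is a small modification which keeps $\Ric_f>\lam g$ and makes both faces strictly convex. If the faces are disjoint, we are done.

Otherwise, extend the metric and the faces slightly beyond $V$. Let $t_1,t_2$ be the signed distances to the faces, negative inside $V$. For large $C$ the functions $v_i=e^{Ct_i}-1$ have positive definite Hessian near the corner. With $\phi$ as in Appendix I, put
\[
v_\delta=v_1+\delta\,\phi\big((v_2-v_1)/\delta\big).
\]
Then $0\le v_\delta-\max(v_1,v_2)\le\delta$, and this difference vanishes where $|v_1-v_2|\ge\delta$. Moreover,
\[
dv_\delta=(1-\phi')dv_1+\phi'dv_2\neq0,\qquad \Hess v_\delta\ge(1-\phi')\Hess v_1+\phi'\Hess v_2>0 .
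\]
Replacing $V$ by $\{v_\delta\le0\}$ near the corner therefore gives a domain $V_\delta\subset V$ with smooth strictly convex boundary. It differs from $V$ only within distance $O(\delta)$ of the corner.

Conditions (M1) and (M3) are clear. For (M2), take a smooth vector field pointing strictly inward along both faces. Its flow for a time $O(\delta)$ maps $V$ into $V_\delta$, has Lipschitz constant $1+O(\delta)$, and moves each point of $V_\delta$ along a path in $V_\delta$ of length $O(\delta)$. Hence the length distance of $V_\delta$ exceeds that of $V$ by at most $O(\delta)$, and $V_\delta$ is $O(\delta)$-dense in $V$.
\end{proof}

\end{document}
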